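\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bD}{\mathbf D}
\newcommand{\bY}{\mathbf Y}
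\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\be}{\mathbf e}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title[Stability of the abelian Higgs vortex without symmetry]{Asymptotic stability in the mean of the abelian Higgs vortex without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the self-dual abelian Higgs model on $\R^{1+2}$. We prove that every solution of degree one with energy close to the Bogomolny bound converges to the family of travelling vortices, locally in the energy norm and along a set of times of density one. The data are not assumed to be symmetric or localized. In particular, the vortex supports no small time-periodic oscillations. Outside the equivariant class the linearized operator has two threshold resonances in addition to its internal mode. The main new points are a virial estimate in the Bogomolny variables which tolerates these resonances, and a proof that the more singular one is damped by the nonlinearity. For the internal mode we use the spectral results of L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani.
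\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the long-time behavior of the degree-one magnetic vortex on the Euclidean plane, under the relativistic flow of the self-dual Ginzburg--Landau energy. We show that a solution of degree one with nearly minimal energy approaches the family of travelling vortices, apart from a set of times of density zero. No symmetry is imposed, and no decay beyond finiteness of the energy. The precise statement is Theorem~\ref{main}.

The fields are a complex scalar $\Phi$ and a real one-form $A$ on $\R^{1+2}$, with metric $\mathrm{diag}(-1,1,1)$. Put $D=d-iA$, $F=dA$, $B=F_{12}$ and $E_j=F_{0j}$. The self-dual abelian Higgs equations are
\begin{equation}\label{AH}
D^\mu D_\mu\Phi+\tfrac12(1-|\Phi|^2)\Phi=0,\qquad \partial^\mu F_{\mu\nu}+\im(\bar\Phi D_\nu\Phi)=0 .
\end{equation}
They are invariant under the Poincar\'e group and under the gauge transformations $(\Phi,A)\mapsto(e^{i\gamma}\Phi,A+d\gamma)$.

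The static solutions are classified in \cite{JT}, and global existence is proved in \cite{BM}. The degree-one vortex is orbitally stable \cite{GS,Gus}, and slow vortex motion on long finite time intervals is described in \cite{Stu}. Asymptotic stability of self-dual vortices is a folklore conjecture for each of the flows generated by the energy; see the discussion in \cite{Zhao}. It is known for the gradient flow \cite{DS}. For the Hamiltonian flows there are two recent results, both under equivariance. Landoulsi and Shahshahani \cite{LS} treated Manton's model, the Schr\"odinger counterpart of \eqref{AH}, on the hyperbolic plane. They take the Bogomolny expression $(D_1+iD_2)\Phi$ as the unknown and use the strong dispersion of that geometry. L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{L1,L2,L3} treated the degree-one vortex of \eqref{AH}. They obtain decay rates for equivariant perturbations which are small in weighted and high-order Sobolev norms. We know of no earlier decay result for general perturbations of a vortex of \eqref{AH}.

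Removing the symmetry changes the problem in two ways. The vortex can move, with a velocity that is altered by the radiation. Also, the linearized operator acquires two threshold resonances, which the equivariant class does not contain. Even in one dimension such resonances are a serious obstacle in the energy space; see \cite{PP}. Here they come on top of an internal mode and of quadratic terms which contain derivatives and are not localized.

\subsection{The Bogomolny structure of the equations}
By a solution we mean a smooth solution of \eqref{AH} on $\R^{1+2}$ with finite energy
\[
\cE=\frac12\int_{\R^2}\Big(|E|^2+B^2+\sum_{\mu=0}^2|D_\mu\Phi|^2+\frac14(1-|\Phi|^2)^2\Big)dx .
\]
The closed two-form $F+d\im(\bar\Phi D\Phi)$ is bounded pointwise by a multiple of the energy density. Its integral over a time slice is $2\pi$ times the degree. Energy and degree are conserved.

Write $y_\pm=y_1\pm iy_2$ for a planar vector or vector operator $y$, and set
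\[
v=(D_t\Phi,\,-iE_+),\qquad f=\big(D_+\Phi,\ B-\tfrac12(1-|\Phi|^2)\big).
\]
In degree one, Bogomolny's identity reads $\cE=\pi+\frac12\|v\|_{L^2}^2+\frac12\|f\|_{L^2}^2$. Since $D_-D_+=D_jD_j+B$ and $[D_t,D_+]=-iE_+$, equations \eqref{AH} and $dF=0$ give the first-order system
\begin{equation}\label{first}
D_tv=-\cB_{\Phi,A}^*f,\qquad D_tf=\cB_{\Phi,A}v,\qquad
\cB_{\Phi,A}=\begin{pmatrix}D_+&\Phi\\ \bar\Phi&\partial_-\end{pmatrix}.
\end{equation}
Here and below, covariant derivatives act as ordinary derivatives on second components. The imaginary part of the last equation in \eqref{first} is Gauss's law. Differentiating that equation in time we get
\begin{equation}\label{beq}
(\partial_t^2-\Delta+|\Phi|^2)f_2=|v_1|^2-|f_1|^2 .
\end{equation}

Up to translation and gauge, the only degree-one solution of $f=0$ is the vortex $Q=U(r)e^{i\theta}$, $A^Q=a(r)d\theta$; see \cite{JT}. With $\rho=U^2$, $W=1-a$ and $B_Q=\frac12(1-\rho)$, it satisfies
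\begin{equation}\label{ode}
U'=WU/r,\qquad a'=rB_Q .
\end{equation}
Both $U$ and $a$ increase from $0$ to $1$. The functions $W$ and $B_Q$ decay exponentially, as do their derivatives. A \emph{travelling vortex} is an image of $(Q,A^Q)$ under a boost, a translation and a gauge transformation.

\subsection{The main result and an outline of its proof}
Let $\mathbf\Phi(t)=(\Phi,A_1,A_2,D_\mu\Phi,F_{\mu\nu})(t,\cdot)$. Let $\mathbf Q_V$ be the same collection of fields, at time zero, for the vortex boosted to velocity $V$. The distance to the travelling vortices on discs of radius $R$ is
\[
d_R(t)=\inf\big\{\|\gamma\cdot\mathbf\Phi(t,y+\cdot)-\mathbf Q_V\|_{L^2(|x|\le R)}:\ y\in\R^2,\ |V|\le\tfrac12,\ \gamma\in H^1_{\rm loc}(\R^2;\R)\big\},
\]
where $\gamma$ acts as a gauge transformation.

\begin{theorem}\label{main}
There is $\eps_0>0$ with the following property. For every $R>0$,
\[
\lim_{T\to\infty}\ \sup\ \frac1T\int_0^Td_R(t)\,dt=0,
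\]
where the supremum is over all solutions of \eqref{AH} of degree one with $\cE\le\pi+\eps_0^2$. Consequently, for each such solution there is a set of times of density one in $[0,\infty)$ along which $d_R(t)\to0$ as $t\to\infty$, for all $R$.
\end{theorem}

The linearized equation has time-periodic solutions, so the convergence is a nonlinear effect.

\begin{coro}\label{cor}
A solution of degree one with $\cE\le\pi+\eps_0^2$ which is periodic in time, up to translation and gauge, is a travelling vortex.
\end{coro}

\begin{remark}
The convergence of the means depends on the energy alone. It therefore passes to rough solutions that are limits of smooth ones in the energy norm. On the other hand, we do not prove that the exceptional set of times can be removed or that the velocity converges, and we obtain no rate. For equivariant, smooth and localized data, \cite{L3} gives more.
\end{remark}

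\begin{remark}
The facts about the internal mode collected in Theorem~\ref{LP} are quoted from \cite{L1}, where they are proved with interval arithmetic. Nothing else below relies on a computer.
\end{remark}

\subsubsection*{Outline of the proof}
We take $(f,v)$ as the unknown. This is the relativistic version of the nonlinear Darboux transform of \cite{LS}; see also \cite{KKO}. The linearized operator becomes the diagonal supersymmetric partner used in \cite{AGM,L1}. Its threshold resonances are $Q$ and $Q/x_+$.

On most long time intervals of a suitable length the vortex moves almost uniformly, so a boost brings it almost to rest. Conservation of momentum then forces the trace of the stress tensor to have mean zero. We show that this mean controls a dispersive norm of the solution, up to quartic errors. Cubic terms are removed by observing that three time frequencies of modulus close to one cannot sum to zero. No normal form is needed, and no derivative is lost. Localized quadratic terms are removed by the RAGE theorem, except for those containing a resonance. For these we test the equation against the resonance, truncated at a radius that depends on the time frequency. This gains a logarithm, which is enough.

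A Gagliardo--Nirenberg inequality reduces the quartic errors to the amplitudes of the internal mode and of the resonance $Q/x_+$. Both amplitudes generate a second harmonic in the continuous spectrum, and this is incompatible with the virial bound unless they vanish. This is the Fermi golden rule mechanism of \cite{Sig,SW}. Combining it with virial estimates goes back to \cite{KMM}, and the use of a truncated generalized eigenfunction follows \cite{KM}. The golden rule for the resonance is proved in Appendix~\ref{appB}.

\medskip
\noindent\textbf{Notation.} Implicit constants never depend on the solution, on $\eps$ or on $T$. The complex $L^2(\R^2)$ inner product $\ip{\cdot,\cdot}$ is linear in its first entry, and $\ip r=(1+r^2)^{1/2}$. We fix a smooth radial nonincreasing cutoff $\zeta$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and put $\zeta_R=\zeta(\cdot/R)$.

\section{The perturbation equations and the linearized operators}

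\subsection{The perturbation equations}
Let $\bD=\nabla-iA^Q$ and $\cB=\cB_{Q,A^Q}$. Since $\bD_+Q=0$,
\begin{equation}\label{Ldef}
\cL:=\cB\cB^*=\begin{pmatrix}H&0\\0&L\end{pmatrix},\qquad
H=\bD_+^*\bD_++1=-\bD_j\bD_j-B_Q+1,\qquad L=-\Delta+\rho .
\end{equation}
The operator $\cL$ is strictly positive. The $L^2$ kernel of $\cB$ is spanned over $\mathbb C$ by the translation mode $Z=(\frac12\bD_-Q,B_Q)$. Indeed, if $\cB u=0$, we may subtract a multiple of $Z$ to arrange $u_1(0)=0$. Then $u_1/Q$ is a bounded $L^2$ solution of $Lg=0$, so $u=0$. Thus $\cB^*\cL^{-1}\cB$ is the orthogonal projection onto $Z^\perp$.

We use Stuart's gauge \cite{Stu}. The following modulation lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{mod}
Consider a solution of degree one with $\cE\le\pi+\eps^2$, where $\eps$ is small. There are a Lipschitz curve $\xi(t)$ with $|\dot\xi|\lesssim\eps$ and a gauge transformation in $H^1_{\rm loc}(\R^{1+2})$ such that, in the coordinates $(t,x-\xi(t))$, the perturbation $u=(\Phi-Q,-i(A-A^Q)_+)$ satisfies
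\[
\|u\|_{H^1}\lesssim\eps,\qquad \im(\cB u)_2=0,\qquad \ip{u,Z}=0 .
\]
Moreover, $u$ is Lipschitz in time with values in $L^2$, and $a_0:=A_0+\dot\xi\cdot A^Q$ lies in $L^\infty_tH^1$.
\end{lemma}

We work in these coordinates unless stated otherwise. We have $\cB_{\Phi,A}=\cB+\cM_u$, where
\[
\cM_uv=(u_2v_1+u_1v_2,\ \bar u_1v_1),\qquad \cM_u^*f=(\bar u_2f_1+u_1f_2,\ \bar u_1f_1).
\]
Put $\mathcal T=\partial_t-\dot\xi\cdot\bD$. The definitions of $f$ and $v$, and the system \eqref{first}, become
\begin{align}
f&=\cB u+\tfrac12\cM_uu,& \mathcal Tu&=v+\dot\xi_+Z+\cB^*(0,ia_0)+(ia_0u_1,0),\label{ueq}\\
\mathcal Tf&=(\cB+\cM_u)v+(ia_0f_1,0),& \mathcal Tv&=-(\cB+\cM_u)^*f+(ia_0v_1,0).\label{fveq}
\end{align}
Our final unknown is $X=(k,h,w)\in H^2\times H^1\times\mathbb C$, defined by
\begin{equation}\label{Xdef}
f=\cL k,\qquad v=\cB^*h+wZ .
\end{equation}
Note that $k_2$ is real.

Let $\chi_\alpha=\chi(\cdot-\alpha)$, $\alpha\in\mathbb Z^2$, be a smooth partition of unity subordinate to the squares $\alpha+(-1,1)^2$. The space $\ell^qH^l$ is normed by the $\ell^q$ norm of the sequence $\|\chi_\alpha g\|_{H^l}$. Thus $\ell^2H^l=H^l$. Set
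\[
\cX^q=\ell^qH^2\times\ell^qH^1\times\mathbb C,\qquad \cY^q=\ell^qH^1\times\ell^qL^2\times\mathbb C,\qquad \|X\|_q=\|X\|_{\cX^q}.
\]
The scalar component is always assigned to the square $\alpha=0$. To record where $X$ is located we use the envelope
\[
m_\alpha=\sum_\beta\ip{\alpha-\beta}^{-5}\big(\|\chi_\beta k\|_{H^2}+\|\chi_\beta h\|_{H^1}+\delta_{\beta0}|w|\big).
\]
It satisfies $m_\beta\lesssim\ip{\alpha-\beta}^5m_\alpha$ and $\|m\|_{\ell^q}\simeq\|X\|_q$. Bogomolny's identity gives $\|X\|_2\lesssim\eps$. We shall use the product rules $H^1\cdot H^1\subset L^2$ and $H^1\cdot L^2\subset H^{-1}$, and the Combes--Thomas bound
\begin{equation}\label{CT}
\|\chi_\alpha\cL^{-1}\chi_\beta\|_{H^l\to H^{l+2}}\lesssim e^{-c|\alpha-\beta|}.
\end{equation}

Let $JX=(h,-\cL k,0)$ and $\bD X=(\bD k,\bD h,0)$. With $f',v'$ associated to $X'$ by \eqref{Xdef}, define the real bilinear map
\[
\cN(X,X')=\Big(\cL^{-1}\cM_{\cB^*k}v',\ -\cL^{-1}\cB\cM^*_{\cB^*k}f',\ -\|Z\|_{L^2}^{-2}\ip{\cM^*_{\cB^*k}f',Z}\Big).
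\]
It is bounded from $\cX^{q_1}\times\cX^{q_2}$ to $\cY^q$ when $\frac1q=\frac1{q_1}+\frac1{q_2}\le1$.

\begin{lemma}\label{eqX}
In the setting of Lemma~\ref{mod},
\begin{equation}\label{env}
\|\chi_\alpha u\|_{H^1}+\|\chi_\alpha v\|_{L^2}\lesssim m_\alpha,\qquad \|\chi_\alpha a_0\|_{H^1}\lesssim m_\alpha^2,\qquad |\dot\xi_++w|\lesssim|w|m_0+m_0^3 .
\end{equation}
Moreover,
\begin{equation}\label{Xeq}
\partial_tX=JX+\dot\xi\cdot\bD X+\cN(X,X)+\cR,\qquad \|\chi_\alpha\cR\|_{\cY^2}\lesssim m_\alpha^3+e^{-c|\alpha|}|w|m_0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{CT}, the operator $\cL^{-1}$ preserves bounds by powers of $m_\alpha$. Since $u\perp Z$, we have $u=\cB^*k-\frac12\cB^*\cL^{-1}\cM_uu$. Iterating this identity and using the smallness of $u$, we get the first bound in \eqref{env}, and also
\begin{equation}\label{uexp}
\big\|\chi_\alpha\big(u-\cB^*k+\tfrac12\cB^*\cL^{-1}\cM_{\cB^*k}\cB^*k\big)\big\|_{H^1}\lesssim m_\alpha^3 .
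\end{equation}
Next apply $\im(\cB\,\cdot)_2$ and $\ip{\cdot,Z}$ to the second equation in \eqref{ueq}. With Gauss's law this gives
\[
(L+\re(\bar Qu_1))a_0=\im\big(\bar u_1(v_1-\dot\xi\cdot\bD Q)\big),\qquad
(\dot\xi_++w)\|Z\|_{L^2}^2=\ip{u,\dot\xi\cdot\bD Z}-\ip{ia_0u_1,Z_1}.
\]
The first equation yields $\|\chi_\alpha a_0\|_{H^1}\lesssim m_\alpha^2+e^{-c|\alpha|}|\dot\xi|m_0$. Inserting this in the second completes the proof of \eqref{env}.

Finally, apply $\cL^{-1}$ to the first equation in \eqref{fveq}, and apply $\cL^{-1}\cB$ and $\ip{\cdot,Z}$ to the second. The terms containing $a_0$ or $u-\cB^*k$ are $O(m_\alpha^3)$. The other terms in $\cR$ are $\dot\xi$ times expressions linear in $X$ which involve $[\bD,\cL]$, $[\bD,\cB^*]$ or $\bD Z$. These have exponentially decaying coefficients.
\end{proof}

We now derive the virial density. The spatial trace of the stress-energy tensor $T^{\mu\nu}$ is
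\[
\Theta=|D_t\Phi|^2+B^2-\tfrac14(1-|\Phi|^2)^2=|v_1|^2+f_2^2+(1-|\Phi|^2)f_2 .
\]
It contains the linear term $(1-\rho)f_2$. By \eqref{ode} we have $LW=1-\rho$, so this term can be removed by testing \eqref{beq} against $W$. Let $\dot f_2=(\cB_{\Phi,A}v)_2$ be the time derivative of $f_2$ in the original coordinates. Then
\begin{equation}\label{Vid}
\frac{d}{dt}\int W\dot f_2\,dx=\int(\cV-\Theta)\,dx,
\end{equation}
where
\[
\cV=(1+W)\big(|v_1|^2-(|\Phi|^2-\rho)f_2\big)+f_2^2-W|f_1|^2-(\dot\xi\cdot\nabla W)\dot f_2 .
\]
By \eqref{env} and \eqref{uexp},
\begin{equation}\label{Vexp}
\int\cV\,dx=\cV_2(X)+\cV_3(X,X,X)+\sum_\alpha O\big(m_\alpha^4+e^{-c|\alpha|}|w|m_0^2\big),
\end{equation}
and this expansion holds square by square. The real trilinear form $\cV_3$ is bounded on $\cX^2\times\cX^4\times\cX^4$, with the factors in any order. The quadratic part is
\begin{equation}\label{V2}
\cV_2(X)=\int(1+W)|v_1|^2+\re\ip{\cA k,\cL k}+\int\re(\bar w\,\partial_+W)\,\re Lh_2,
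\end{equation}
where $\cA g=\big(-WHg_1,\ Lg_2-2(1+W)\bar Q(\cB^*g)_1\big)$.

\subsection{The operators $H$ and $L$}
We quote the following from \cite{L1}. Part (i) is contained in Theorem 1.1 there and the remark after it. Part (ii) is the nonvanishing of the Fermi golden rule coefficient for the self-interaction of the first internal mode, which is part of \cite[Proposition 4.3]{L1}. The operator $\mathbf L$ of that paper is the restriction of $\cB^*\cB$ to functions of the form $e^{i\theta}g(r)$, and $\mathbf N$ below is the quadratic part of its nonlinearity.

\begin{theorem}[\cite{L1}]\label{LP}
\textup{(i)} On radial functions, $L$ has exactly one eigenvalue $\omega^2$ below $1$, and $0.777<\omega^2<0.778$. The equation $Lg=g$ has no nonzero bounded radial solution.

\textup{(ii)} Let $Y$ be the real normalized eigenfunction, let $(y_1,y_2)=(UY,-Y')$, and let
\[
\mathbf N=e^{i\theta}\Big(-\tfrac32Uy_1^2+\tfrac{2W}ry_1y_2-Uy_2^2,\ \ \tfrac Wry_1^2-2Uy_1y_2\Big).
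\]
Then $\ip{\mathbf N,\mathbf g}\ne0$ for some bounded solution $\mathbf g=e^{i\theta}g(r)$ of $\cB^*\cB\mathbf g=4\omega^2\mathbf g$.
\end{theorem}

In the angular sector $e^{iN\theta}$ with $N\ne0$, the Birman--Schwinger operator of $L-1$ at zero energy is positive and has trace
\[
\frac1{2|N|}\int_0^\infty(1-\rho)r\,dr=\frac1{|N|}.
\]
Its rank exceeds one, so its norm is less than $1/|N|$. Hence
\begin{equation}\label{BS}
\ip{(L-1)g,g}\gtrsim\|\nabla g\|_{L^2}^2\qquad\text{if $g$ has no radial part.}
\end{equation}
In every sector, $H-1$ and $L-1$ are exponentially small perturbations of Bessel operators near infinity. Hence $\cL$ has no eigenvalue above $1$, and its generalized eigenfunctions there are $O(r^{-1/2})$ together with their derivatives.

The functions
\[
\bY_0=(Q,0),\qquad \bY_1=(Q/x_+,0)=(U/r,0),\qquad \bY_2=(0,Y)
\]
are smooth and satisfy $\cL\bY_j=\omega_j^2\bY_j$, with $\omega_0=\omega_1=1$ and $\omega_2=\omega$. The first two are not in $L^2$. For $R\ge2$ put
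\[
\Xi_{j,R}=\frac{\zeta_R\bY_j}{\int\zeta_R|\bY_j|^2}\quad(j=0,1),\qquad \Xi_{2,R}=\bY_2,
\]
so that $\ip{\bY_i,\Xi_{j,R}}=\delta_{ij}$. Let $P$ be the orthogonal projection onto $\bY_2^\perp$. For $g\in H^1$ define
\[
c_j(g)=\ip{g,\Xi_{j,2}},\qquad \tilde g=g-\sum_{j=0}^2c_j(g)\bY_j,\qquad |g|_*^2=\ip{(\cL-1)Pg,g}\ge0 .
\]

\begin{lemma}\label{coer}
For $l=1,2$ and $g\in H^l$,
\begin{align}
\|\bD\tilde g\|_{H^{l-1}}+\|\ip r^{-3/2}\tilde g\|_{L^2}&\lesssim|\cL^{\frac{l-1}2}g|_*,\label{c1}\\
\|g-c_1(g)\bY_1-c_2(g)\bY_2\|_{\ell^4H^l}^2&\lesssim\|g\|_{H^l}\,|\cL^{\frac{l-1}2}g|_* .\label{c2}
\end{align}
In particular, $\cL$ has no eigenvalue on the range of $P$. Moreover, for $j=0,1,2$ and $R\ge2$,
\begin{equation}\label{c3}
R^{-2}|\ip{\tilde g,\Xi_{j,R}}|+|\ip{g,(\cL-\omega_j^2)\Xi_{j,R}}|\lesssim\frac{|g|_*}{R\log R}.
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives
\[
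|g|_*^2=\|\bD_+\tilde g_1\|_{L^2}^2+\ip{(L-1)\tilde g_2,\tilde g_2}=\|\bD\tilde g\|_{L^2}^2-\int B_Q(|\tilde g_1|^2+2|\tilde g_2|^2).
\]
Suppose that \eqref{c1} fails for $l=1$. Then there is a sequence with $|g|_*\to0$ and $\|\ip r^{-3/2}\tilde g\|_{L^2}=1$. Along it $\bD\tilde g$ is bounded in $L^2$, and so is $\ip r^{-5/4}\tilde g$, by Hardy's inequality applied to $|\tilde g|$. Hence a subsequence of the $\tilde g$ converges to some $\phi\ne0$ with
\[
\bD\phi\in L^2,\qquad c_j(\phi)=0,\qquad \bD_+\phi_1=0,\qquad L\phi_2=\phi_2 .
\]
The function $\phi_1/Q$ is holomorphic except for at most a simple pole at $0$, and its derivative is square integrable near infinity. It is therefore a combination of $1$ and $1/x_+$, and $c_0(\phi)=c_1(\phi)=0$ forces $\phi_1=0$. By \eqref{BS}, $\phi_2$ is radial. It cannot grow like $\log r$, so it is bounded, and it vanishes by Theorem~\ref{LP}(i). This is a contradiction.

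For $l=2$, note that $\|(\cL-1)\tilde g\|_{L^2}\le|\cL^{1/2}g|_*$. Integrating by parts once more bounds $\bD\bD\tilde g$, since the curvature terms are localized.

For \eqref{c2}, let $g'=\tilde g+c_0\bY_0$ be the function to be estimated, and consider
\[
\phi=\bar Q\tilde g_1+c_0=\bar Qg_1'+c_0(1-\rho).
\]
The first expression gives $\|\nabla\phi\|_{L^2}\lesssim|g|_*$. The second gives $\|\phi\|_{L^{2,\infty}}\lesssim\|g\|_{L^2}$, since $\bY_1\in L^{2,\infty}$. Splitting into low and high frequencies and using Bernstein's inequality, we obtain
\[
\|\phi\|_{L^4}^2\lesssim\|\phi\|_{L^{2,\infty}}\|\nabla\phi\|_{L^2}\lesssim\|g\|_{L^2}|g|_* .
\]
The same bound holds for $\tilde g_2$, and $|c_0|\lesssim\|\phi\|_{L^4}+|g|_*$. On the square $\alpha$, the $H^l$ norm of $g'$ is controlled by the $L^4$ norms of $\phi$ and $\tilde g_2$ there, the $H^{l-1}$ norm of $\bD\tilde g$ there, and $e^{-c|\alpha|}|c_0|$. Summing over $\alpha$ proves \eqref{c2}.

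The left side of \eqref{c3} vanishes for $j=2$. For $j=0,1$ its second term is at most $|g|_*\|\bD_+\Xi_{j,R}\|_{L^2}$, and the last factor is $O(R^{-2})$ or $O((R\log R)^{-1})$ respectively. By \eqref{c1}, $|\ip{\tilde g,\Xi_{0,R}}|\lesssim R^{1/2}|g|_*$. For $j=1$ only the radial part $\phi$ of $\tilde g_1$ contributes. It satisfies $|\bD\phi|\ge a|\phi|/r$, so $\|\ip r^{-1}\phi\|_{L^2}\lesssim|g|_*$. This gives $|\ip{\tilde g,\Xi_{1,R}}|\lesssim R|g|_*/\log R$.
\end{proof}

The next lemma identifies the quadratic form that will come out of \eqref{V2}. Define the exponentially decaying functions $\bG_0=\frac12W\bY_0$, $\bG_1=\frac12W\bY_1$, $\bG_2=\frac12r\partial_r\bY_2$, and put
\[
b_j(g)=\ip{g,(\cL-\omega_j^2)\bG_j}.
\]
Since $b_j(\bY_i)=0$ for all $i$ and $j$, we have $b_j(g)=b_j(\tilde g)$.

\begin{lemma}\label{comm}
Let $K=\mathrm{diag}\big(-iB_Q\partial_\theta+W(\frac12-\rho),\ 1-\rho-W\rho\big)$. For $g\in H^1$,
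\[
\int(1+W)|(\cB^*g)_1|^2+\re\ip{\cA g,g}=|g|_*^2+\ip{K\tilde g,\tilde g}+2\re\sum_{j=0}^2\overline{c_j(g)}\,b_j(g).
\]
\end{lemma}

\begin{proof}
We have $(\cB^*g)_1=-\bD_-g_1+Qg_2$. The mixed terms on the left cancel, leaving
\[
\int(1+W)|\bD_-g_1|^2-\re(W\bar g_1Hg_1)+|\nabla g_2|^2-W\rho|g_2|^2 .
\]
If $g_1=\phi(r)e^{iN\theta}$, then $|\bD_\pm g_1|=|\phi'\mp\frac{N-a}r\phi|$. Integrating by parts with \eqref{ode}, we find
\begin{align*}
\int(1+W)|\bD_-g_1|^2&=\int(1+W)|\bD_+g_1|^2+2B_Q(N+2W)|g_1|^2,\\
\re\int W\bar g_1Hg_1&=\int W|\bD_+g_1|^2+\big(W+B_Q(N+W)-\tfrac12W\rho\big)|g_1|^2 .
\end{align*}
So the left side equals $\ip{(\cL-1+K)g,g}$. A computation in each sector shows that $\cL-1+K=\frac12[\cL,r\partial_r]$. By \eqref{ode}, $\frac12r\partial_r\bY_j-\bG_j$ is a multiple of $\bY_j$. Hence $(\cL-1+K)\bY_j=(\cL-\omega_j^2)\bG_j$. It remains to expand $g=\tilde g+\sum c_j\bY_j$.
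\end{proof}

Finally we record the second harmonics generated by $\bY_1$ and $\bY_2$. With $u^{(2)}=\cB^*\bY_2=e^{i\theta}(y_1,y_2)$, they are
\[
\bS_1=\big(2\bD_-(U^3r^{-2}e^{-i\theta}),\,0\big),\qquad
\bS_2=-\cB\cM^*_{u^{(2)}}\cB u^{(2)}-2\omega^2\cM_{u^{(2)}}u^{(2)} .
\]
Both are smooth and $O(r^{-3})$.

\begin{lemma}\label{FGR}
For $j=1,2$ there is a solution of $\cL\be_j=4\omega_j^2\be_j$ with $|\be_j|+|\nabla\be_j|\lesssim\ip r^{-1/2}$ and $\ip{\bS_j,\be_j}\ne0$. The function $\be_1$ has the form $(\phi(r)e^{-2i\theta},0)$.
\end{lemma}

\begin{proof}
A direct calculation gives $\mathbf N=-\frac12\cB^*\cM_{u^{(2)}}u^{(2)}-\cM^*_{u^{(2)}}\cB u^{(2)}$. With $\mathbf g$ from Theorem~\ref{LP} and $\be_2=\cB\mathbf g$, we get $\ip{\bS_2,\be_2}=4\omega^2\ip{\mathbf N,\mathbf g}\ne0$. The case $j=1$ is proved in Appendix~\ref{appB}.
\end{proof}

\section{Proof of Theorem~\ref{main}}
We first treat vortices that are almost at rest, in Proposition~\ref{prop}. In Subsection~\ref{ss:end} we reduce the theorem to this case.

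\subsection{The main proposition}

\begin{prop}\label{prop}
There is $\eps>0$ with the following property. Consider a sequence of solutions of degree one with $\cE\le\pi+\eps^2$, and times $T_n\to\infty$, such that $\sup_{[0,T_n]}|\xi_n|=o(T_n)$. Then the corresponding envelopes satisfy
\[
\frac1{T_n}\int_0^{T_n}m_0(t)^2\,dt\longrightarrow0 .
\]
\end{prop}

The proof is divided into several lemmas. We suppress the index $n$ and write $\M=T^{-1}\int_\R dt$. All $L^p$ norms in time refer to the measure $T^{-1}dt$ on $\R$. The Fourier transform in time is normalized to be an isometry for this measure.

\begin{lemma}\label{loc}
There are $R=R_n\to\infty$, a time cutoff $\vartheta$ supported in $[0,T]$, and a function $\fe(t)$ with $\|\fe\|_{L^2}\to0$, such that $\underline X=(\underline k,\underline h,\underline w)=\vartheta(\zeta_Rk,\zeta_Rh,w)$ satisfies
\begin{equation}\label{Geq}
\partial_t\underline X=J\underline X+G,\qquad G=\dot\xi\cdot\bD\underline X+\cN(\underline X,\underline X)+\cR_1+\cR_2 .
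\end{equation}
The remainders are supported in $[0,T]$, and on this interval
\begin{gather*}
\|\cR_1\|_{\cY^{4/3}}\lesssim\|\underline X\|_4^3+|\underline w|\,\|\underline X\|_4,\qquad \|\cR_2\|_{\cY^2}\lesssim\fe,\\
|\dot\xi|\lesssim|\underline w|+\|\underline X\|_4^3+\fe,\qquad m_0\lesssim\|\underline X\|_4+\fe .
\end{gather*}
Moreover,
\begin{equation}\label{vir}
\big|\M\big(\cV_2(\underline X)+\cV_3(\underline X,\underline X,\underline X)\big)\big|\lesssim\M\big(\|\underline X\|_4^4+|\underline w|\,\|\underline X\|_4^2\big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Recall that $\sum m_\alpha^2\lesssim1$. By the pigeonhole principle we can choose $R$ with $1+\sup|\xi|=o(R)$ and $R=o(T)$, such that
\[
\fe_0^2:=\sum_{R/4\le|\alpha|\le8R}m_\alpha^2
\]
has mean $o(1)$ over $[0,T]$. Take $\vartheta=1$ on $[1,T-1]$ with $|\vartheta'|\lesssim1$. Put $\fe=\fe_0+R^{-1}+1_{\{\vartheta\ne1\}}$ on $[0,T]$, and $\fe=0$ elsewhere.

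When $\vartheta\ne1$ all terms are bounded, and hence are $O(\fe)$. When $\vartheta=1$, multiply \eqref{Xeq} by $\zeta_R$ and compare square by square. For $|\alpha|\le R/2$, the envelopes of $X$ and $\underline X$ differ by $O(R^{-4})$. By \eqref{CT}, so do the multilinear expressions formed from them. For $|\alpha|\ge4R$ only exponentially small tails remain. On the other squares every term is $O(m_\alpha)$. This proves \eqref{Geq} and the four bounds.

In the original coordinates, conservation of momentum gives
\[
\frac d{dt}\int\zeta_R\,x_jT^{0j}\,dx=\int\zeta_R\,\Theta\,dx+O\Big(\int_{R\le|x|\le2R}T^{00}dx\Big).
\]
The integral on the left is $O(R)=o(T)$, and the error is $O(\fe)$ because $|\xi|=o(R)$. So $\int\zeta_R\Theta$ has mean $o(1)$ over $[0,T]$. By \eqref{Vid}, in which all coefficients decay exponentially, the same is true of $\int\zeta_R\cV$. Comparing square by square in \eqref{Vexp} gives \eqref{vir}.
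\end{proof}

From now on we drop the underlines. Define
\[
\cD=|\cL^{1/2}k|_*^2+|h|_*^2+|w|^2,\qquad \Lambda^2=\M\cD,\qquad s^2=\M\|X\|_4^4,\qquad \Sigma=s+\Lambda,\qquad \sigma=s+\eps\Lambda .
\]
It suffices to prove $s\to0$. Assume instead that $s$ is bounded below along a subsequence. Take $n$ so large that $\|\fe\|_{L^2}$ and the term $o(1)$ in \eqref{vir} are at most $\eps s^2$. Lemma~\ref{loc} then gives
\begin{equation}\label{Gb}
\|1_{[0,T]}\dot\xi\|_{L^2}\lesssim\Sigma,\qquad \|G-\cN(X,X)\|_{L^2\cY^2}\lesssim\eps\Sigma,\qquad \|G\|_{L^2\cY^2}\lesssim\sigma .
\end{equation}
We write $G=(G_k,G_h,G_w)$. We call a quantity \emph{negligible} if for every $\delta>0$ its modulus is at most $\delta\Sigma^2+C_\delta\sigma^2$, with $C_\delta$ independent of $\eps$ and $n$. For example, $\sigma\Sigma$ is negligible.

Let $I=\{\tau:\frac34\le|\tau|\le\frac54\}$, and note that $I+I$ is disjoint from $I$. Let $\Pi$ be a Fourier multiplier in time whose symbol is smooth, real, even, supported in $I$, and equal to $1$ near $\pm[\omega,1]$. Put $X^\circ=X-\Pi X$.

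\begin{lemma}\label{band}
We have $\|X^\circ\|_{L^2\cX^2}\lesssim\Sigma$ and $|\M\cV_3(X,X,X)|\lesssim s\Sigma$. Moreover, for $j=0,1,2$,
\begin{equation}\label{osc}
\partial_tc_j(k)=c_j(h)+O_{L^2}(\Sigma),\qquad \partial_tc_j(h)=-\omega_j^2c_j(k)+O_{L^2}(\Sigma).
\end{equation}
\end{lemma}

\begin{proof}
Let $\cL_0=P+\omega^2(1-P)$. Since $\|(\cL-\cL_0)k\|_{L^2}^2\le\cD$, equations \eqref{Geq} and \eqref{Gb} give $\partial_t(k,h)=(h,-\cL_0k)+O_{L^2L^2}(\Sigma)$. This implies \eqref{osc}. The frequencies of this oscillator are $\pm1$ and $\pm\omega$, so Plancherel's theorem gives $\|(k^\circ,h^\circ)\|_{L^2L^2}\lesssim\Sigma$. To get the first claim, apply the inequality $\|X\|_2^2\lesssim\|(k,h)\|_{L^2}^2+\cD$ to $X^\circ$.

Since $0\notin I+I+I$, we have $\M\cV_3(\Pi X,\Pi X,\Pi X)=0$. Each remaining term has a factor $X^\circ$, and we place the other two factors in $L^4\cX^4$.
\end{proof}

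The same idea shows that the source $G$ is effectively cubic at frequencies in $I$.

\begin{lemma}\label{pair}
Suppose that $\|\Psi\|_{L^2(\cY^2)^*}\lesssim1$ and $\|\Psi\|_{L^4(\cY^{4/3})^*}\lesssim s^{1/2}$, and that the part of $\Psi$ with time frequencies outside $I$ is $O(\Sigma)$ in $L^2(\cY^2)^*$. Suppose also that one of the following holds:
\[
\textup{(a)}\ \ \|\Psi\|_{L^\infty(\cY^2)^*}\lesssim\eps,\qquad\qquad \textup{(b)}\ \ \|\bD\Psi\|_{L^4(\cX^4)^*}\lesssim s^{1/2}.
\]
Then $|\M\ip{G,\Psi}|\lesssim\sigma\Sigma$.
\end{lemma}

\begin{proof}
The term $\cN(\Pi X,\Pi X)$ is $O(s)$ in $L^2\cY^2$ and has no frequencies in $I$. It contributes $O(s\Sigma)$. The terms $\cN(X^\circ,X)$, $\cN(\Pi X,X^\circ)$ and $\cR_1$ are $O(s^{1/2}\Sigma)$ in $L^{4/3}\cY^{4/3}$, so they also contribute $O(s\Sigma)$. The term $\cR_2$ contributes $O(s^2)$.

It remains to treat $\dot\xi\cdot\bD X$. In case (b), integrating by parts in space gives the bound $\Sigma\,s^{1/2}s^{1/2}$. In case (a), we use \eqref{c1} and $\bD\bY_j=O(r^{-2})$ to write
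\[
\bD X=O_{\cY^2}(\cD^{1/2})+O_{\cY^{4/3}}(\|X\|_4).
\]
This gives the bound $\Sigma(\eps\Lambda+s)$.
\end{proof}

Here is a first consequence. Let $\cA'$ be $\cA$ or $(\cL-1)P$. Then
\[
\frac d{dt}\ip{\cA'k,h}=\ip{\cA'h,h}-\ip{\cA'k,\cL k}+\ip{G_k,\cA'^*h}+\ip{\cA'k,G_h}.
\]
Lemmas~\ref{band} and \ref{pair}(a) apply to the last two terms. For a fixed Schwartz function $g$ we can differentiate $w\ip{k,g}$ and $\bar w\ip{k,g}$ in the same way. We obtain
\begin{equation}\label{equi}
\big|\M\ip{\cA'k,\cL k}-\M\ip{\cA'h,h}\big|+\big|\M\,w\ip{h,g}\big|+\big|\M\,\bar w\ip{h,g}\big|\lesssim\sigma\Sigma .
\end{equation}
The next two lemmas dispose of the localized terms in Lemma~\ref{comm}.

\begin{lemma}\label{rage}
The quantity $\Lambda_{\rm loc}^2:=\M\|\ip r^{-2}\tilde h\|_{L^2}^2$ is negligible.
\end{lemma}

\begin{proof}
Let $y=(\cL-1)^{1/2}P(\cL^{1/2}k,h)$. Then $\|y\|_{L^2L^2}\le\Lambda$ and
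\[
\partial_ty=\mathcal Jy+g,\qquad \mathcal J(y_1,y_2)=\cL^{1/2}(y_2,-y_1),\qquad \|\cL^{-1/2}g\|_{L^2L^2}\lesssim\sigma .
\]
By Lemma~\ref{coer}, the skew-adjoint operator $\mathcal J$ has no eigenvalues on $(PL^2)^2$, and $\ip r^{-2}\tilde h=\mathcal Cy$ for a compact operator $\mathcal C$. Given $\delta$, choose a spectral projection $P'=1_{[0,N]}(\cL)$ with $\|\mathcal C(1-P')\|\le\delta$. By the RAGE theorem \cite[Theorem XI.115]{RS} there is $S$ such that
\[
\frac1S\int_0^S\|\mathcal Ce^{t'\mathcal J}y_0\|^2dt'\le\delta^2\|y_0\|^2\qquad\text{for all }y_0\in(PL^2)^2.
\]
For $0\le t'\le S$, Duhamel's formula gives $P'y(\cdot+t')=e^{t'\mathcal J}P'y+O_{L^2L^2}(C_\delta\sigma)$. Apply $\mathcal C$, take the square of the $L^2L^2$ norm, and average in $t'$. This yields $\Lambda_{\rm loc}\lesssim\delta\Lambda+C_\delta\sigma$.
\end{proof}

\begin{lemma}\label{cross}
For $j=0,1,2$, the mean of $\overline{c_j(h)}\,b_j(h)$ is negligible.
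\end{lemma}

\begin{proof}
Write $c=c_j(h)$ and $b=b_j(h)$, so that $\|c\|_{L^4}\lesssim s^{1/2}$ and $\|b\|_{L^2}\lesssim\Lambda_{\rm loc}$. Let $\tau$ be the time frequency, let $\lambda=\tau^2-\omega_j^2$, and let $0<\eta\le\frac1{10}$. By \eqref{osc}, the region $|\lambda|\ge\eta$ contributes at most $C_\eta\Sigma\Lambda_{\rm loc}$. The region $|\lambda|<\eta$ is contained in $I$. There we use the equation
\begin{equation}\label{hhat}
(\cL-\omega_j^2)\hat h=\lambda\hat h+\hat S,\qquad S=\partial_tG_h-\cL G_k .
\end{equation}

\emph{Step 1: two test functions.} Put $R(\tau)=|\lambda|^{-1/2}$, and define $\Upsilon$ by either of the formulas
\[
\hat\Upsilon=1_{|\lambda|<\eta}\,\mathrm{sgn}(\lambda)\,\hat c\;\Xi_{j,R(\tau)},\qquad\qquad \hat\Upsilon=1_{|\lambda|<\eta}\,\hat c\;\bG_j .
\]
We claim that $|\M\ip{S,\Upsilon}|\lesssim\sigma\Sigma$, uniformly in $\eta$.

Fix $x$. As a function of $R\ge2$, the quantity $\Xi_{j,R}(x)$ has supremum and total variation $O(\ip r^{-1})$. For its covariant derivatives of any fixed positive order the bound is $O(\ip r^{-2})$. Indeed, the normalizing factor in $\Xi_{j,R}$ is monotone in $R$, and $\nabla^l\zeta_R(x)$ has variation $O(\ip r^{-l})$. For $j=0$ one also uses that $\zeta_R(x)=0$ unless $R\ge r/2$, in which case the normalizing factor is $O(\ip r^{-2})$.

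Multipliers of bounded variation are bounded on $L^4(\R)$, by the Marcinkiewicz theorem. Hence $\Psi=(\cL\Upsilon,\partial_t\Upsilon,0)$ satisfies
\[
\|\Psi(\cdot,x)\|_{L^4}\lesssim s^{1/2}\ip r^{-1},\qquad \|\bD\Psi(\cdot,x)\|_{L^4}\lesssim s^{1/2}\ip r^{-2}.
\]
Now $\ip r^{-1}\in\ell^4L^2$ and $\ip r^{-2}\in\ell^{4/3}L^2$, and $\Xi_{j,R}$ is bounded in $H^2$. By Minkowski's inequality and Plancherel's theorem, Lemma~\ref{pair}(b) applies. Since $\M\ip{S,\Upsilon}=-\M\ip{G,\Psi}$, the claim follows.

\emph{Step 2: the logarithmic gain.} Pair \eqref{hhat} with $\Xi_{j,R(\tau)}$. By \eqref{c3},
\[
\lambda\hat c=-\ip{\hat S,\Xi_{j,R(\tau)}}+O\Big(\frac{|\lambda|^{1/2}\,|\hat h|_*}{|\log\eta|}\Big)\qquad\text{for }0<|\lambda|<\eta .
\]
Multiply by $\mathrm{sgn}(\lambda)\overline{\hat c}$ and integrate. Step 1 and the Cauchy--Schwarz inequality give
\begin{equation}\label{loggain}
\int_{|\lambda|<\eta}|\lambda|\,|\hat c|^2\,d\tau\lesssim\frac{\Lambda^2}{|\log\eta|^2}+\sigma\Sigma .
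\end{equation}

\emph{Step 3: conclusion.} Pair \eqref{hhat} with $\bG_j$, which is orthogonal to $\bY_i$ for $i\ne j$. By \eqref{c1},
\[
\hat b=\ip{\hat S,\bG_j}+O\big(|\lambda|(|\hat c|+|\hat h|_*)\big).
\]
Multiply by $\overline{\hat c}$ and integrate over $|\lambda|<\eta$, using Step 1 and \eqref{loggain}. Altogether,
\[
|\M\,\bar c\,b|\lesssim\big(|\log\eta|^{-2}+\eta\big)\Lambda^2+\sigma\Sigma+C_\eta\Sigma\Lambda_{\rm loc}.
\]
Choose $\eta$ small, and then apply Lemma~\ref{rage}.
\end{proof}

\begin{lemma}\label{virial}
If $\eps$ is small enough, then $\Lambda\lesssim s$.
\end{lemma}

\begin{proof}
By \eqref{vir} and Lemma~\ref{band}, $\M\cV_2(X)$ is negligible. Insert $v_1=(\cB^*h)_1+wZ_1$ in \eqref{V2}. By \eqref{equi} we may replace $\ip{\cA k,\cL k}$ by $\ip{\cA h,h}$ and discard the terms bilinear in $w$ and $h$. Lemma~\ref{comm} now shows that
\[
\M\Big(|h|_*^2+|w|^2\int(1+W)|Z_1|^2+\ip{K\tilde h,\tilde h}+2\re\sum_j\overline{c_j(h)}\,b_j(h)\Big)
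\]
is negligible. The third term is $O(\Lambda\Lambda_{\rm loc})$. So the third and fourth terms are negligible, by Lemmas~\ref{rage} and \ref{cross}. By \eqref{equi} again, $\M|\cL^{1/2}k|_*^2=\M|h|_*^2+O(\sigma\Sigma)$. Thus $\Lambda^2$ is negligible, that is,
\[
\Lambda^2\le\delta(s+\Lambda)^2+C_\delta(s+\eps\Lambda)^2 .
\]
Fix $\delta=\frac18$ and take $\eps$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
We now know that $\Sigma\lesssim s$. Define the amplitudes
\[
z_\pm=\tfrac12\big(c_1(k)\pm ic_1(h)\big),\qquad z_0=\tfrac12\big(c_2(k)+i\omega^{-1}\re c_2(h)\big),
\]
and the corresponding part of $X$,
\[
X_z=\Big((z_++z_-)\bY_1+(z_0+\bar z_0)\bY_2,\ \ -i(z_+-z_-)\bY_1-i\omega(z_0-\bar z_0)\bY_2,\ \ 0\Big).
\]
Since $c_2(k)$ is real, \eqref{osc} gives $\im c_2(h)=O_{L^2}(s)$. Together with \eqref{c2} and $\|X\|_2\lesssim\eps$, this shows that $\|X-X_z\|_{L^4\cX^4}^2\lesssim\eps s$. Therefore, using \eqref{Gb},
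\begin{equation}\label{red}
s^2\lesssim\M\big(|z_+|^4+|z_-|^4+|z_0|^4\big),\qquad \|G-\cN(X_z,X_z)\|_{L^2\cY^2}\lesssim\eps^{1/2}s .
\end{equation}

Assign the frequencies $\pm1$ and $\omega$ to $z_\pm$ and $z_0$, and the opposite frequencies to their conjugates. If $M$ is a quadratic monomial in these six variables, with total frequency $\Omega_M$, then \eqref{osc} gives
\begin{equation}\label{mono}
\|M\|_{L^2}\lesssim s,\qquad \|(\partial_t+i\Omega_M)M\|_{L^2}\lesssim\eps s .
\end{equation}
It follows that $|\M\,M'\bar M|\lesssim\eps s^2$ if $\Omega_{M'}\ne\Omega_M$, and that $\|\Pi M\|_{L^2}\lesssim\eps s$ if $\Omega_M\notin I$.

Take $(M,\Omega,j)$ to be $(z_\pm^2,\pm2,1)$ or $(z_0^2,2\omega,2)$. In each case $\Omega\notin I$. For a large radius $\varrho$ put
\[
\mathcal I(X)=\ip{h-i\Omega k,\ \zeta_\varrho\be_j},
\]
with $\be_j$ from Lemma~\ref{FGR}. By \eqref{Geq},
\[
(\partial_t+i\Omega)\,\mathcal I(X^\circ)=-\ip{k^\circ,[\cL,\zeta_\varrho]\be_j}+(1-\Pi)\,\mathcal I(G),\qquad \|[\cL,\zeta_\varrho]\be_j\|_{L^2}\lesssim\varrho^{-1/2}.
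\]
Multiply by $\bar M$ and take the mean, integrating by parts in time on the left. By Lemma~\ref{band}, \eqref{red} and \eqref{mono},
\begin{equation}\label{gold}
\big|\M\,\bar M\,\mathcal I(\cN(X_z,X_z))\big|\le\big(C\varrho^{-1/2}+C_\varrho\eps^{1/2}\big)s^2 .
\end{equation}

Let $u=\cB^*k$, $f=\cL k$ and $v=\cB^*h$ be formed from $X_z$. Then
\[
\mathcal I(\cN(X_z,X_z))=\ip{-\cB\cM_u^*f-i\Omega\cM_uv,\ \cL^{-1}(\zeta_\varrho\be_j)}.
\]
This is a linear combination of quadratic monomials, and only those of frequency $\Omega$ matter in \eqref{gold}. For $\Omega=2\omega$ the only one is $z_0^2$, and its coefficient in the first entry is $\bS_2$.

For $\Omega=\pm2$ the candidates are $z_\pm^2$, $z_\pm\bar z_\mp$ and $\bar z_\mp^2$. The last does not occur. The coefficient of the second has first component in the sector $e^{2i\theta}$, so it is orthogonal to $\cL^{-1}(\zeta_\varrho\be_1)$. Since $\cB^*\bY_1=(-\bD_-(U/r),\bar QU/r)$ and $\bD_+Q=0$, the coefficient of $z_\pm^2$ is
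\[
\big(4\bar Q\,(U/r)\,\bD_-(U/r),\ 0\big)=\bS_1 .
\]

Thus \eqref{gold} bounds $|\ip{\bS_j,\cL^{-1}(\zeta_\varrho\be_j)}|\,\M|M|^2$. We have $\cL^{-1}(\zeta_\varrho\be_j)=\Omega^{-2}\zeta_\varrho\be_j+O_{L^2}(\varrho^{-1/2})$. So, by Lemma~\ref{FGR}, the inner product tends to a nonzero limit as $\varrho\to\infty$. Summing over the three choices of $M$ and using \eqref{red}, we arrive at
\[
s^2\le\big(C\varrho^{-1/2}+C_\varrho\eps^{1/2}\big)s^2 .
\]
Choosing $\varrho$ large and then $\eps$ small gives $s=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{ss:end}
Let $\eps$ be given by Proposition~\ref{prop}, and take $\eps_0\ll\eps^2$. Lemma~\ref{mod} shows that $d_R\le1$. Suppose that the first assertion fails. Then there are $R,\delta>0$ and a sequence of solutions for which $d_R$ has mean at least $2\delta$ on $[0,T]$, where $T=T_n\to\infty$.

\emph{Step 1: an interval of almost uniform motion.} Let $N=N_n\to\infty$ be integers growing so slowly that $TN^{-N^2}\to\infty$. For $0\le i\le N^2$, divide $[0,T]$ into $N^i$ equal intervals, and let $V_i(t)$ be the average of $\dot\xi$ over the interval containing $t$. The differences $V_{i+1}-V_i$ are orthogonal, and $|\dot\xi|\le1$. So for some $i<N^2$ the mean of $|V_{i+1}-V_i|^2$ is at most $N^{-2}$.

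On all but a fraction $1/N$ of the intervals of generation $i$, the mean of $|V_{i+1}-V_i|^2$ is then at most $1/N$. On each such interval, $\xi$ differs from an affine function of slope $V_i$ by at most $3N^{-1/2}$ times the length. Also, $d_R$ has mean at least $\delta$ on a fraction at least $\delta$ of the intervals. For large $n$ some interval has both properties. Translating and renaming, we may assume that
\begin{equation}\label{bad}
\frac1T\int_0^Td_R\,dt\ge\delta,\qquad \xi(0)=0,\qquad \sup_{[0,T]}|\xi(t)-Vt|=o(T),\qquad |V|\lesssim\eps_0 .
\end{equation}

\emph{Step 2: the boost.} Pass to the frame $(t',x')$ moving with velocity $V$. Apply Stokes' theorem with the cutoff $\zeta_\varrho(x)$ between the planes $t=0$ and $t'=0$, both to the energy current of the new frame and to the two-form defining the degree. By the local energy inequality, the errors due to the cutoff are bounded by a multiple of
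\[
\varrho^{-1}\int_{|t|\le\varrho/2}\int_{|x|\ge\varrho}T^{00}\,dx\,dt\le\int_{|x|\ge\varrho/2}T^{00}(0,x)\,dx,
\]
which tends to $0$ as $\varrho\to\infty$. So the boosted solution has degree one and energy at most $(1+C|V|)\cE\le\pi+\eps^2$. Let $\xi'$ and $m'$ be its curve and its envelope.

The graph of $\xi$ lies within a bounded distance of the graph of $\xi'$. To see this, integrate the scalar $(1-|\Phi|^2)^2$ over a unit ball in space-time. By Lemma~\ref{mod} the result is bounded below if the ball is centered on the first graph. It is $O(\eps^2+e^{-cd})$ if the ball is at distance $d$ from the second. Hence the piece of the first graph over $[0,T]$ corresponds to an interval $0\le t'\le T'$ with $T'\simeq T$, on which $|\xi'|=o(T')$ by \eqref{bad}. Proposition~\ref{prop} gives
\[
\int_0^{T'}m_0'(t')^2\,dt'=o(T).
\]

\emph{Step 3: return to the original frame.} Let $R'=C(R+1)$ with $C$ large. For integers $0\le i\le T'$ consider the cylinders
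\[
\mathcal C_i=\{|t'-i|\le R',\ |x'-\xi'(i)|\le R'\}.
\]
Put the boosted solution in the gauge of Lemma~\ref{mod}. By \eqref{env}, the fields $(\Phi,A_\mu,D_\mu\Phi,F_{\mu\nu})$ differ from those of the static vortex centered at $\xi'(i)$ by at most $\delta_i$ in $L^2(\mathcal C_i)$, where
\[
\delta_i^2=C_R\int_{|t'-i|\le R'}m_0'(t')^2\,dt' .
\]
These fields are tensors. In the original frame, the solution is therefore within $C\delta_i$ of a vortex travelling with velocity $V$, in $L^2(\mathcal C_i)$. The gauge transformation lies in $H^1_{\rm loc}$ on almost every slice of constant $t$.

For each $t\in[0,T]$ there is an $i$ such that $\mathcal C_i$ contains the disc of radius $R$ about the center of the $i$-th vortex at time $t$. By Fubini's theorem,
\[
\int_0^Td_R(t)^2\,dt\lesssim\sum_i\delta_i^2=o(T),
\]
which contradicts \eqref{bad}. This proves the first assertion.

A bounded nonnegative function whose means tend to zero converges to zero along a set of density one. Applying this to $\sum_{R\in\mathbb N}2^{-R}d_R$ gives the second assertion. \qed

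\begin{proof}[Proof of Corollary~\ref{cor}]
The functions $d_R$ are periodic, so by Theorem~\ref{main} they vanish almost everywhere. Fix $t$ with $d_R(t)=0$ for all $R\in\mathbb N$, and choose nearly optimal parameters $(y,V,\gamma)$ as $R\to\infty$. The points $y$ stay bounded because the energy is finite. The functions $\gamma$ stay bounded in $H^1_{\rm loc}$ modulo $2\pi$. Passing to a limit, we find that the data at time $t$ are those of a travelling vortex. Uniqueness for the Cauchy problem, up to gauge, finishes the proof.
\end{proof}

\appendix
\section{Modulation and choice of gauge}\label{appA}
We prove Lemma~\ref{mod}. The argument is of a standard type; see \cite{Stu,Gus}, and \cite{Hal} for quantitative static results in all degrees.

\emph{Step 1: compactness.} Consider static configurations of degree one with $\|f_n\|_{L^2}\to0$. We claim that $u_n\to0$ in $H^1$ along a subsequence, after translations and gauge transformations.

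In the Coulomb gauge on a disc, the energy bounds $(\Phi_n,A_n)$ in $H^1$. The conditions $f_n\to0$ and $\operatorname{div}A_n=0$ form an elliptic system, so a subsequence converges strongly in $H^1$ on smaller discs. Thus every sequence of translates has a local limit, modulo gauge, which solves $f=0$ and has energy at most $\pi$. By \cite{JT} this limit is the vacuum or a translate of $Q$.

If the energy $\cE_\alpha$ in the square $\alpha+(-1,1)^2$ is small, then the Coulomb gauge and Poincar\'e's inequality give a gauge there with $\|(\Phi-1,A)\|_{H^1}^2\lesssim\cE_\alpha$. On an overlap, two such gauges differ by a real function $\gamma_{\alpha\beta}$ with $\|\gamma_{\alpha\beta}\|_{H^2}^2\lesssim\cE_\alpha+\cE_\beta$. These functions are uniformly small, so they form an additive cocycle. The gauges can therefore be glued with the partition of unity $\chi_\alpha$.

If all local limits were the vacuum, this would give a global gauge with $(\Phi_n-1,A_n)\in H^1$, and the degree would be zero. So after translation the limit is $Q$, and it carries all the energy. On the squares outside a large disc we then have gauges with $\|u_n\|_{H^1}^2\lesssim\cE_\alpha+e^{-c|\alpha|}$. Gluing these in the same way to the gauge on the disc proves the claim.

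\emph{Step 2: the orthogonality conditions.} Let $\tau_y$ be translation by $y$, followed by the gauge transformation $-\int_0^1y\cdot A^Q(x+ty)\,dt$. This map preserves the class $u\in H^1$, and it sends $u=0$ to $y_+Z+O_{H^1}(|y|^2)$.

A gauge transformation $\gamma\in H^2$ changes $u$ by $\cB^*(0,i\gamma)$ to first order, and so it changes $\im(\cB u)_2$ by $L\gamma$. By the implicit function theorem we can arrange $\im(\cB u)_2=0$ after applying $\tau_y$, continuously in small $y$. Then
\[
\ip{u,Z}=y_+\|Z\|_{L^2}^2+O(|y|^2)+o(1)\qquad\text{as }\eps\to0 .
\]
By Brouwer's theorem this vanishes for some $y=o(1)$. Finally, $\|u\|_{H^1}\lesssim\|\cB u\|_{L^2}\lesssim\|f\|_{L^2}+\|u\|_{H^1}^2$, so $\|u\|_{H^1}\lesssim\eps$.

\emph{Step 3: dependence on time.} Start from the temporal gauge. There the configurations at times $t_0$ and $t$ differ by $O(\eps|t-t_0|)$ in $L^2$. Hence $u(t)$ is obtained from $u(t_0)+O_{L^2}(\eps|t-t_0|)$ by applying $\tau_y$, with $y=\xi(t)-\xi(t_0)$, and then a gauge transformation $\gamma$.

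Let $|t-t_0|\le1$. Comparing $|\Phi|$ at the two times shows that $|y|\lesssim\eps$. Then $\nabla\gamma$ and $(e^{i\gamma}-1)Q$ are $O(\eps)$ in $L^2$. By Poincar\'e's inequality on the squares, $\|\gamma\|_{H^1}\lesssim\eps$ after subtracting a multiple of $2\pi$. Expanding, we get
\[
u(t)-u(t_0)=y_+Z+\cB^*(0,i\gamma)+O_{L^2}\big(\eps(|t-t_0|+|y|+\|\gamma\|_{H^1})\big).
\]
The left side and the first two terms on the right are mutually orthogonal for $\re\ip{\cdot,\cdot}$. Therefore
\[
\|u(t)-u(t_0)\|_{L^2}+|y|+\|\gamma\|_{H^1}\lesssim\eps|t-t_0| .
\]
This gives the asserted regularity, since $a_0$ is almost everywhere the weak limit of $\gamma/(t-t_0)$. \qed

\section{The Fermi golden rule for the threshold resonance}\label{appB}
We prove Lemma~\ref{FGR} for $j=1$. Let $g$ be the regular solution of
\[
g''+\frac3rg'+pg=0,\qquad g(0)=1,\qquad p=3-B_Q-\frac{a(2+a)}{r^2}.
\]
Since $\bD_+\bD_+^*=-\bD_j\bD_j+B_Q$, this equation says that $(\bD_+\bD_+^*-3)(rg\,e^{-i\theta})=0$. Hence $\be_1=(\frac13\bD_+^*(rg\,e^{-i\theta}),0)$ satisfies $\cL\be_1=4\be_1$ and has the required form and decay. Moreover,
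\[
\ip{\bS_1,\be_1}=-4\pi\Gamma,\qquad \Gamma=\int_0^\infty U^3g\,dr .
\]
We show that $\Gamma>0$. Put $\kappa=4aW/r^2$ and $c=U'(0)>0$.

\emph{Step 1: inequalities for the profile.} We claim that
\begin{equation}\label{prof}
a\le\rho,\qquad \kappa\le1-\rho,\qquad U\le c\,r\,e^{-a/2}.
\end{equation}
The function $\phi=\rho-a$ vanishes at $0$ and at $\infty$. By \eqref{ode} it satisfies $\phi''-\phi'/r=\rho(\phi-\kappa)$, which excludes a negative minimum.

The function $\psi=r^2(1-\rho)-4aW$ also vanishes at both ends, and $\psi'=2r(2a(1-\rho)-W\rho)$. At a critical point, $\psi''$ has the sign of
\[
\Big(\log\frac{a(1-\rho)}{W\rho}\Big)'=\frac{r^2(1-\rho)^2-4aW^2}{2aWr(1-\rho)} .
\]
Since $1-\rho\le W$, the numerator is at most $W\psi$. So $\psi$ has no negative minimum either.

Finally, $B_Q$ decreases, so $a\ge\frac12r^2B_Q$. Thus $(\log(U/r))'=-a/r\le-a'/2$.

\emph{Step 2: $-\frac25\le g\le1$.} By \eqref{ode} and \eqref{prof},
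\[
(r^2p)'=r\big(6-2B_Q+W\rho-(1+a)(1-\rho)\big)\ge4r .
\]
Hence $2\le p\le3$. The Bessel function $J_1$ has maximum less than $0.582$, and its first positive zero exceeds $3.83$. By Sturm comparison, $g>0$ for $r\le2.2$. Also, up to the first zero of $g$,
\[
rg\le\sqrt2J_1(\sqrt2r)\le\min(r,0.83).
\]
The function $y=rg$ satisfies $(r\partial_r)^2y+(r^2p-1)y=0$. From its first maximum on, $r^2p-1$ is positive and increasing, so $y^2+(ry')^2/(r^2p-1)$ is nonincreasing. Thus $|y|\le0.83$ everywhere, and $|g|<\frac25$ for $r\ge2.2$.

\emph{Step 3: a singular test function.} For $r>0$, equation \eqref{ode} gives
\[
(3-\bD_+\bD_+^*)\Big(\frac U{r^2}\,\phi(r)e^{-i\theta}\Big)=\frac U{r^2}\Big(\phi''-\frac{1+2a}r\phi'+(2+\rho)\phi\Big)e^{-i\theta}.
\]
For $\phi=\frac12(1+\rho)$ the bracket equals $3\rho+(1-\rho)^2-\kappa\rho$. Multiply by $rg\,e^{i\theta}$ and integrate against $r\,dr$. By Green's formula the left side reduces to the boundary term at the origin, which equals $c$. Using $a$ as the variable of integration, we get
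\[
\frac{3\Gamma}c=1-2\int_0^1\Big(1-\rho-\frac{\kappa\rho}{1-\rho}\Big)\,g\,\frac U{cr}\,da .
\]
By \eqref{prof} the bracket lies in $[-1,1-a]$. By Step 2 its product with $g$ is at most $\max(1-a,\frac25)$. The integral is therefore at most
\[
\int_0^1\max\big(1-a,\tfrac25\big)e^{-a/2}\,da=4e^{-3/10}-\tfrac45e^{-1/2}-2<0.48 .
\]
Hence $\Gamma>0$. \qed

\end{document}
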